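# Orbit intersections of rational functions and the Galois theory of iterated preimages

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if two complex rational functions of degree at least two have orbits with infinite intersection, then they have a common iterate. This extends the theorem of Ghioca, Tucker and Zieve from polynomials to all rational functions, as conjectured by Pakovich. More generally, we describe the intersection of any curve in $(\mathbb P^1)^r$ with a product of $r$ orbits. We also extend the Müller–Zieve theorem on decompositions of iterates to all non-special rational functions. The proofs rest on a rigidity theorem for the Galois action on the tree of iterated preimages.

## 1. Introduction

Write $f^n$ for the $n$-th iterate of $f\in\mathbb C(z)$, and $O_f(x)=\{f^n(x):n\ge0\}$. A function of degree $d\geq 2$ is *special* if it is a Lattès map or is conjugate to $z^{\pm d}$ or $\pm T_d$, where $T_d$ is the Chebyshev polynomial. Genus always means geometric genus, and $\mathbb N$ contains $0$.

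### Results

**Theorem A.** *Let $f,g\in\mathbb C(z)$ have degree at least $2$. If $O_f(x)\cap O_g(y)$ is infinite for some $x,y\in\mathbb P^1(\mathbb C)$, then $f^a=g^b$ for some $a,b\ge1$.*

This is the case of the diagonal in the following higher-rank dynamical Mordell–Lang theorem.

**Theorem B.** *Let $r\ge 2$, let $f_1,\dots,f_r\in\mathbb C(z)$ have degree at least $2$, and let $z_1,\dots,z_r\in\mathbb P^1(\mathbb C)$. Let $V\subset(\mathbb P^1)^r$ be an irreducible curve on which no coordinate is constant. Suppose that $V$ contains infinitely many points of $\prod_i O_{f_i}(z_i)$. Then there is a vector $\mathbf a$ of positive integers with*
$$(f_1^{a_1},\dots,f_r^{a_r})(V)=V,$$
*and $\{\mathbf n\in\mathbb N^r:(f_i^{n_i}(z_i))_i\in V\}$ is a finite union of sets of the form $\mathbf n+\mathbb N\mathbf a$.*

Behind these results are two geometric theorems.

**Theorem C.** *Let $f,g$ have degree at least $2$, with $f$ non-special. Let $V\subset(\mathbb P^1)^2$ be an irreducible curve on which no coordinate is constant. If $(f^n,g^n)^{-1}(V)$ has a component of genus at most $1$ for every $n$, then $(f^a,g^b)(V)=V$ for some $a,b\geq1$.*

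**Theorem D.** *For each $d\ge2$ there is an integer $N(d)$ with the following property. If $f$ is non-special of degree $d$ and $f^n=X\circ Y$ with $X,Y\in\mathbb C(z)$, then*
$$X=f^i\circ X',\qquad Y=Y'\circ f^{i'},\qquad X'\circ Y'=f^m$$
*for some $X',Y'\in\mathbb C(z)$ and $i,i',m\ge0$ with $m<N(d)$.*

The maps $z^6$ and $z^{12}$ show that "non-special" is needed in both. Theorem C also gives a bound independent of the starting points.

**Corollary.** *Let $K\subset\mathbb C$ be a finitely generated field. Let $f,g\in K(z)$ have degree at least $2$ and no common iterate, with $f$ non-special. Then $f^n(\mathbb P^1(K))\cap g^n(\mathbb P^1(K))$ is finite for some $n$. In particular, $\#(O_f(x)\cap O_g(y))$ is bounded independently of $x,y\in\mathbb P^1(K)$.*

### Previous work

- Ghioca, Tucker and Zieve [GTZ1, GTZ2] proved Theorem A for polynomials, and Theorem B for polynomials when $V$ is a line. Müller and Zieve [MZ] proved Theorem D for polynomials. These proofs use Ritt's decomposition theory, which does not extend to rational functions.
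- Wang [W] proved Theorem A for finite Blaschke products.
- Pakovich [P3] proved Theorems A and D for *tame* functions, those for which $f(X)=f(Y)$ has no component of genus at most $1$ except the diagonal. No function of degree $2$, and no function of the form $h(z^n)$ with $n\geq 2$, is tame. He also proved Theorem A when $f$ or $g$ is special, and showed in general that $\deg f$ and $\deg g$ must have the same prime divisors. The introduction of [P3] conjectures the extensions of [GTZ2] and [MZ] proved here.
- After work of Xie, Yang and Zheng [XYZ], a recent preprint of Y. Zhang [Z] proves the dynamical Mordell–Lang conjecture for split maps. There all coordinates are iterated the same number of times. With a height comparison, this yields Theorems A and B when the degrees are pairwise multiplicatively dependent. It does not cover, for example, degrees $6$ and $12$.

**What is new.** Theorems A and B hold with no restriction on the type of the functions or on the relation between their degrees. Theorems C and D and the Corollary hold for every non-special $f$. None of the results listed above is used in the proofs.

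### Method

We work with the tree of iterated preimages. A similar tree appears in Jones and Rouse [JR], who study the arithmetic of an orbit by asking which Galois elements fix an end of the tree. For an algebraic group, any two ends differ by an element of the Tate module, so the Galois group acts by affine maps [JR, Proposition 3.1].

We root our tree at a transcendental point $t$. An *end* is then a sequence $(x_n)_{n\ge0}$ in $\overline{\mathbb C(t)}$ with $x_0=t$ and $f(x_{n+1})=x_n$. For an isogeny of $\mathbb G_m$ or of an elliptic curve, torsion points are constants. So adjoining a second end to the first does not enlarge the field, and the genus stays at most $1$. Our main step is a converse: low genus for even one pair of ends forces $f$ to come from an algebraic group.

**Theorem E.** *Let $f$ be non-special of degree at least $2$. If $(x_n)$ and $(x_n')$ are distinct ends, then $\mathbb C(x_n,x_n')$ has genus at least $2$ for all large $n$.*

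We pass from the tree to arithmetic by Faltings's theorem. The reduction of orbit problems to curves of low genus comes from [GTZ1, P3]. The principle that low-genus fibre products of very unequal degrees force low-genus Galois closures is due to Pakovich [P1, P2]. Lemmas 3.2 and 4.2(b) are field-theoretic counterparts of his results, and we prove them directly.

## 2. Notation and quoted results

Fix an algebraic closure $\Omega$ of $\mathbb C(t)$. All subfields of $\Omega$ considered below properly contain $\mathbb C$, and all automorphisms fix $\mathbb C$. Such a subfield is a *function field* if it is finitely generated over $\mathbb C$, and a *tower* otherwise. It is *low* if every function field inside it has genus at most $1$.

A *place* is a nontrivial valuation that is trivial on $\mathbb C$, up to equivalence. We write $h(v)\in\mathbb P^1(\mathbb C)$ for the value of $h$ at $v$. The ramification index $e_v(U'/U)$ is the index of value groups, possibly infinite. The local degree of $f$ at $p$ is $\deg_pf$.

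We use the following classical facts.

**(F1) Riemann–Hurwitz.** If $E'/E$ is an extension of function fields of degree $n$, then
$$2\operatorname{genus}(E')-2=n\,(2\operatorname{genus}(E)-2)+\sum_p\bigl(n-\#\{p'\mid p\}\bigr).$$
In particular, genus does not decrease in extensions. If $E'$ is low, the sum is at most $2n$. Then at most $2n$ places of $E'$ are ramified over $E$, and there are at most $2n$ branch points.

**(F2) Abhyankar's lemma.** Let $E_1,\dots,E_s$ lie between function fields $E$ and $E'$, and let $v$ be a place of $E'$. Then $e_v(E_1\cdots E_s/E)=\operatorname{lcm}_i e_v(E_i/E)$. Equivalently, $e_v(E'/E_1\cdots E_s)=\gcd_i e_v(E'/E_i)$.

**(F3) Finite subgroups of $\mathrm{PGL}_2(\mathbb C)$.** A finite Galois extension $E'/E$ with $E'$ of genus $0$ has at most three branch points. If its degree exceeds $60$, then either it has degree $n$ and ramification indices $(n,n)$, or it has degree $2n$ and indices $(2,2,n)$.

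**(F4) Special maps** [Mi, §§2–4]. Call $p$ *exceptional* if $f^{-2}(p)=\{p\}$. Every other point has infinite backward orbit. The map $f$ is special if and only if there is a positive integer valued function $\nu$ on the non-exceptional points, equal to $1$ outside a finite set, such that
$$\nu(f(p))=\deg_pf\cdot\nu(p).$$
In that case $\nu\neq1$ at no more than four points, and $\nu\le6$. Moreover, $f\circ\pi=\pi\circ\alpha$, where $\alpha$ is an endomorphism of a group $\mathbb G$ that is $\mathbb G_m$ or an elliptic curve, and $\pi$ is a morphism from $\mathbb G$ onto the set of non-exceptional points. (Milnor allows $\alpha$ to be affine. Move a fixed point to the origin.)

**(F5) Faltings** [FW, Chapter VI]. An irreducible curve with infinitely many points over a finitely generated subfield of $\mathbb C$ has genus at most $1$.

**(F6) Mordell–Lang** [McQ]. An irreducible curve in a complex semiabelian variety that meets a finitely generated subgroup in an infinite set is a coset of a connected algebraic subgroup. In particular, for $u,u'\in\mathbb C^\times$, the equation $uX+u'Y=1$ has finitely many solutions in any finitely generated subgroup of $\mathbb C^\times$.

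## 3. Low fields

**Lemma 3.1.** *Let $E_1,E_2$ be low extensions of degree at most $n$ of a function field $E$. If a subfield $H\subset E_1E_2$ has genus at least $2$, then $[E_1E_2:H]\le2n^3$.*

*Proof.* The extension $E_1E_2/E$ has degree at most $n^2$. By (F1) and (F2) it has at most $4n$ branch points. Since $E$ is low, (F1) gives $\operatorname{genus}(E_1E_2)-1\le2n^3$. Applied to $E_1E_2/H$, it gives $\operatorname{genus}(E_1E_2)-1\ge[E_1E_2:H]$. ∎

**Lemma 3.2.** *Every low tower $U$ is contained in a largest low field $\widehat U$. The extension $\widehat U/U$ is Galois. For every tower $U'\subset\widehat U$ we have $\widehat{U'}=\widehat U$.*

*Proof.* Suppose $U(a_1)$ and $U(a_2)$ are low, and let $H\subset U(a_1,a_2)$ be a function field. Choose a function field $E_0\subset U$ with $H\subset E_0(a_1,a_2)$, and put $n=\max_i[E_0(a_i):E_0]$. As $U$ is a tower, there is a function field $E$ with $E_0\subset E\subset U$ and $[E:E_0]>2n^5$. Then
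$$[E(a_1,a_2):H]\ge [E:E_0]/n^2>2n^3.$$
By Lemma 3.1, $H$ has genus at most $1$. So $U(a_1,a_2)$ is low.

The finite low extensions of $U$ are therefore closed under compositum. Their union $\widehat U$ is low and contains every low extension of $U$. It is stable under $\operatorname{Gal}(\Omega/U)$, hence Galois over $U$.

If $U'\subset\widehat U$ is a tower, then $\widehat U\subset\widehat{U'}$ by maximality. Thus $\widehat{U'}$ is a low extension of $U$, and equality follows. ∎

Clearly $\gamma\widehat U=\widehat{\gamma U}$ for every automorphism $\gamma$ of $\Omega$.

Let $L$ be low and let $E\subset L$ be a function field. For a place $p$ of $E$, put
$$\delta_E(p)=\sup_{E'}\left(1-\frac{\#\{p'\mid p\}}{[E':E]}\right),$$
where $E'$ runs over the finite extensions of $E$ in $L$ and $p'$ over places of $E'$. Then $\delta_E(p)>0$ exactly when $p$ ramifies in $L$. The expression in parentheses does not decrease when $E'$ grows, so (F1) gives
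$$\sum_p\delta_E(p)\le2.\tag{1}$$

**Lemma 3.3.** *The field $L$ contains at most $M(n)=(n!)^{2n+2}$ extensions of $E$ of degree at most $n$.*

*Proof.* A branch point $p$ of such an extension has $\delta_E(p)\ge1/n$. By (1), all these extensions are unramified outside a single set of at most $2n$ places. The fundamental group of a curve of genus at most $1$ with at most $2n$ punctures is generated by $2n+2$ elements. Each subgroup of index at most $n$ is the stabilizer of $1$ under some homomorphism to $S_n$, and there are at most $M(n)$ such homomorphisms. ∎

## 4. Rigidity of an end

Let $f$ have degree $d\ge2$. Let $(x_i)_{i\in\mathbb Z}$ be elements of $\Omega\setminus\mathbb C$ with $f(x_{i+1})=x_i$. An end gives such a sequence by putting $x_{-i}=f^i(x_0)$. Set
$$F=\bigcup_i\mathbb C(x_i),\qquad L=\widehat F.$$
This makes sense because $F$ is a low tower. The *shift* $x_i\mapsto x_{i-1}$ is an automorphism of $F$. Extend it to an automorphism $\sigma$ of $\Omega$. Then $\sigma L=L$.

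Call $L$ *flat* if it contains a function field of genus $1$, or if it contains a field $\mathbb C(z)$ over which it is unramified outside $z=0,\infty$.

**Lemma 4.1.** *If $L$ is flat, then $f$ is special.*

*Proof.* We first find a nonzero differential $\omega$ of $L/\mathbb C$ such that $\operatorname{Aut}(L)$ preserves the line $\mathbb C\omega$.

Suppose $L$ contains a function field of genus $1$. Any two such subfields lie in a third, and regular differentials pull back to regular differentials. So the regular differentials of all these subfields span a single line $\mathbb C\omega$.

In the other case, every finite extension of $\mathbb C(z)$ in $L$ has the form $\mathbb C(z^{1/n})$. Since $L$ is a tower, it is ramified over this field at exactly the zero and the pole of $z^{1/n}$. Let $z'$ be another function with the defining property of $z$. Then
$$\mathbb C(z,z')=\mathbb C(z^{1/n})=\mathbb C(z'^{1/n'}),$$
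and the divisors of the two generators have the same support. Hence $dz'/z'$ is a constant multiple of $\omega=dz/z$, as required.

Write $\omega=h\,dx_0$ with $h\in L$. Elements of $\operatorname{Gal}(L/F)$ multiply $h$ by constants. These constants form a finite group, because $h$ has finitely many conjugates. Hence $h^m\in F$ for some $m\ge1$, and $\omega^m=R(x_k)(dx_k)^m$ for some $k$ and some rational function $R$.

Apply $\sigma$, which sends $x_k$ to $f(x_k)$. We find that the $m$-differential $\theta=R(u)(du)^m$ on $\mathbb P^1$ satisfies $f^*\theta=\lambda\theta$ with $\lambda\in\mathbb C^\times$. Put $\rho(p)=1+\operatorname{ord}_p(\theta)/m$. Then $\rho=1$ outside a finite set, and
$$\rho(p)=\deg_pf\cdot\rho(f(p)).$$
A non-exceptional point $p$ equals $f^n(q)$ for some $n$ and some $q$ with $\rho(q)=1$. So $1/\rho(p)=\deg_qf^n$ is a positive integer. Now apply (F4) with $\nu=1/\rho$. ∎

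**Lemma 4.2.** *Suppose $L$ is not flat.*

*(a) For each function field $E\subset L$, the automorphisms of $L$ that preserve $E$ induce a finite group on $E$.*

*(b) The degree $[L:F]$ is finite.*

*Proof.* All function fields in $L$ have genus $0$.

(a) At least three places of $E$ ramify in $L$, since otherwise $L$ is flat. So for small $\varepsilon>0$ the set $\{p:\delta_E(p)\ge\varepsilon\}$ has at least three elements. It is finite by (1), and the automorphisms in question preserve it. Only finitely many Möbius transformations do so.

(b) Suppose not. Then $L$ contains Galois extensions $F(a)/F$ of arbitrarily large finite degree. For large $k$, the minimal polynomial of $a$ over $F$ has coefficients in $\mathbb C(x_k)$ and splits in $\mathbb C(x_k,a)$. Applying $\sigma^k$, we see that $L$ contains Galois extensions of $\mathbb C(x_0)$ of arbitrarily large finite degree.

The finite Galois extensions of $\mathbb C(x_0)$ in $L$ are closed under compositum. By (F3), they have at most three branch points altogether. Fix one of them, $E$, of degree greater than $60$ and branched at all these points. Its indices are $(n,n)$ or $(2,2,n)$ with $n>30$. In both cases exactly two places $p_1,p_2$ of $E$ have index $n$.

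Any larger such extension $E'$ has the same branch points. Its indices are therefore $(n',n')$ or $(2,2,n')$ respectively. So $E'/E$ is unramified outside $p_1,p_2$, and hence totally ramified at both. As $[E':E]$ is unbounded, $\delta_E(p_1)=\delta_E(p_2)=1$. By (1), no other place of $E$ ramifies in $L$. Thus $L$ is flat, a contradiction. ∎

**Proposition 4.3.** *If $L$ is not flat, then every automorphism of $L$ that fixes $x_0$ fixes $F$ pointwise.*

*Proof.* Replacing $f$ by $f^m$ and $(x_i)$ by $(x_{mi})$ does not change $x_0$, $F$ or $L$. So we may assume that every periodic critical point of $f$ is fixed.

Let $\Gamma_i$ be the stabilizer of $x_i$ in $\operatorname{Aut}(L)$. Then $\Gamma_{i+1}\subset\Gamma_i$ and $\sigma\Gamma_i\sigma^{-1}=\Gamma_{i-1}$. Hence $s=[\Gamma_i:\Gamma_{i+1}]\le d$ is independent of $i$. We must show that $s=1$. Suppose $s\ge2$.

For $k\geq0$, let $E_k$ be the function field generated by the orbit $\Gamma_{-k}x_0$. This orbit has $s^k$ elements, and $\mathbb C(x_0)=E_0\subset E_1\subset\cdots$. The group $\Gamma_{-k}$ induces on $E_k$ a finite group of order at least $s^k$ that fixes $x_{-k}$. By Lemma 4.2(a), the chain $(E_k)$ cannot stabilize. We obtain a contradiction by bounding $[E_k:\mathbb C(x_0)]$.

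For a place $v$ of $L$, the points $x_j(v)$ form a backward orbit of $f$, and
$$\prod_{j>i}\deg_{x_j(v)}f\ \le\ e_v(L/\mathbb C(x_i))\ \le\ [L:F]\prod_{j>i}\deg_{x_j(v)}f.\tag{2}$$
A non-periodic point occurs at most once in a backward orbit. So the factor $[L:F]$ and the non-periodic points together contribute at most
$$C=[L:F]\prod_{p\in\mathbb P^1(\mathbb C)}\deg_pf<\infty$$
to the right side of (2).

Take $k$ with $s^k>\max(60,2C)$. By (F3), some place of $E_k$ has ramification index at least $s^k/2>C$ over $\mathbb C(x_{-k})$. By (2), $f$ has a periodic critical point $c$. It is fixed. Put $\mu=\deg_cf\ge2$, and let $k\geq 0$ be arbitrary again.

*Case 1: $f^{-1}(c)=\{c\}$.* For $\gamma\in\Gamma_{-k}$ we have $f^k(\gamma x_0)=x_{-k}$. So $\mathbb C(\gamma x_0)/\mathbb C(x_{-k})$ is totally ramified, of index $d^k$, above $x_{-k}=c$. By (F2), every place of $E_k$ above $x_{-k}=c$ also has index $d^k$, and so is unramified over $\mathbb C(x_0)$.

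Thus the place $x_0=c$ has exactly $[E_k:\mathbb C(x_0)]$ extensions to $E_k$. It has only one extension to $F$, hence at most $[L:F]$ extensions to $L$. Therefore $[E_k:\mathbb C(x_0)]\le[L:F]$.

*Case 2: $f(q)=c$ for some $q\ne c$.* Fix $T\geq1$ with $\mu^T>C$. We claim that, for every place $v$ of $L$,
$$x_{T+1}(v)=q\quad\Longrightarrow\quad(\gamma x_1)(v)=c\ \text{ for all }\gamma\in\Gamma_{-k}.\tag{3}$$
Indeed, $x_j(v)=c$ for $j\le T$, so (2) gives $e_v(L/\mathbb C(x_{-k}))\ge\mu^{T+k}$. The place $w=v\circ\gamma$ has the same index over $\mathbb C(x_{-k})$, because $\gamma$ fixes $x_{-k}$. It satisfies $x_j(w)=(\gamma x_j)(v)$, and in particular $x_{-k}(w)=c$. So every $x_j(w)$ either equals $c$ or is non-periodic.

If $x_1(w)\neq c$, then $x_j(w)=c$ for at most $k$ indices $j>-k$. By (2), the index of $w$ is then at most $C\mu^k<\mu^{T+k}$. This contradiction proves (3).

Let $E'$ be the function field generated by $x_{T+1}$ and $\Gamma_{-k}x_1$. It contains $E_k$. Let $S$ be the set of places of $E'$ above $x_{T+1}=q$. Since $q$ is not periodic, neither is any of its iterated preimages. So by (2), each place in $S$ has index at most $C$ over $\mathbb C(x_{T+1})$. Hence
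$$\#S\ge[E':\mathbb C(x_{T+1})]/C.$$

Let $v\in S$ and $\gamma\in\Gamma_{-k}$. We have $\gamma x_0=f(\gamma x_1)$, so (3) shows that $\mu$ divides $e_v(E'/\mathbb C(\gamma x_0))$. By (F2), with base field $\mathbb C(x_{-k})$, the number $\mu$ divides $e_v(E'/E_k)$. Thus every place in $S$ is ramified over $E_k$, and (F1) gives $\#S\le2[E':E_k]$. Therefore
$$[E_k:\mathbb C(x_0)]=\frac{d^{T+1}\,[E':\mathbb C(x_{T+1})]}{[E':E_k]}\le2Cd^{T+1}.$$

In both cases the bound is independent of $k$, which is the required contradiction. ∎

**Proof of Theorem E.** Let $F$ and $F'$ be the towers generated by the two ends. The isomorphism $F\to F'$ given by $x_n\mapsto x_n'$ extends to an element $\gamma\in\operatorname{Gal}(\Omega/\mathbb C(t))$.

The fields $\mathbb C(x_n,x_n')$ increase with $n$. So if the conclusion fails, they all have genus at most $1$, and $FF'$ is low. Then $F'\subset L$, and Lemma 3.2 gives $\gamma L=\widehat{F'}=L$. By Lemma 4.1 and Proposition 4.3, $\gamma$ fixes every $x_n$. So the two ends coincide. ∎

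## 5. Uniformity and decompositions of iterates

**Proposition 5.1.** *For each $d\geq2$ there is $k=k(d)\geq1$ with the following property. If $f$ is non-special of degree $d$, then every component of the curve*
$$\{(u,u')\in(\mathbb P^1)^2: f^k(u)=f^k(u'),\ f^{k-1}(u)\ne f^{k-1}(u')\}\tag{4}$$
*has genus at least $2$.*

*Proof.* Let $\Sigma_k$ be the set of non-special maps of degree $d$ for which (4) has a component of genus at most $1$.

This set is constructible in the variety of rational maps of degree $d$. Indeed, by (F4), being special is a first-order condition on the coefficients, so it is constructible. Having a component of genus at most $1$ is constructible in any algebraic family of curves. To see this, spread out the geometric components of the generic fibre and their smooth projective models, and apply Noetherian induction on the base.

The map $(f,f)$ sends components at level $k+1$ to components at level $k$ and does not increase genus. So $\Sigma_{k+1}\subset\Sigma_k$.

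Suppose $f$ lies in every $\Sigma_k$. For each $k$, consider the pairs $(u,u')\in f^{-k}(t)^2$ with $f^{k-1}(u)\neq f^{k-1}(u')$ and $\mathbb C(u,u')$ low. These form an inverse system of nonempty finite sets. An element of the inverse limit is a pair of ends contradicting Theorem E. Hence $\bigcap_k\Sigma_k=\emptyset$.

The Zariski closures of the $\Sigma_k$ stabilize to a closed set $Z$, and each $\Sigma_k$ contains a dense open subset of $Z$. If $Z$ were nonempty, Baire's theorem would give $\bigcap_k\Sigma_k\neq\emptyset$. So some $\Sigma_k$ is empty. ∎

For the rest of this section, $f$ is non-special of degree $d$, and we use the notation of Section 4. Put $B=2d^{5k}$ with $k=k(d)$.

**Proposition 5.2.** *If a function field $E\subset L$ contains $x_0$ but not $x_1$, then $[E:\mathbb C(x_0)]\le B$.*

*Proof.* Choose $\gamma\in\operatorname{Gal}(\Omega/E)$ with $\gamma x_1\ne x_1$. Then $(x_k,\gamma x_k)$ is a generic point of a component of (4). So $H=\mathbb C(x_k,\gamma x_k)$ has genus at least $2$.

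The field $E(x_k)\subset L$ and its conjugate $E(\gamma x_k)$ are low, and have degree at most $d^k$ over $E$. Lemma 3.1 gives $[EH:H]\le2d^{3k}$. Also $[H:\mathbb C(x_0)]\le d^{2k}$. Multiplying these bounds proves the claim. ∎

Let $\mathcal E$ be the set of extensions of $\mathbb C(x_0)$ in $L$ of degree at most $B$. By Lemma 3.3, $\#\mathcal E\le M(B)$.

**Proof of Theorem D.** Take $N(d)=M(B)$. Put $u=Y(x_n)$, so that $X(u)=x_0$. Let $i$ be maximal with $x_i\in\mathbb C(u)$, and let $j$ be minimal with $u\in\mathbb C(x_j)$. Then $0\le i\le j\le n$. Proposition 5.2, applied to $\sigma^i\mathbb C(u)$, gives $[\mathbb C(u):\mathbb C(x_i)]\le B$.

For $i\le l\le j$ it follows that $[\mathbb C(u,x_l):\mathbb C(x_l)]\le B$, so $\sigma^l\mathbb C(u,x_l)\in\mathcal E$. The least $m$ such that this field lies in $\mathbb C(x_m)$ is $j-l$. These $j-i+1$ fields are therefore distinct, and $j-i<N(d)$.

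Write $x_i=X'(u)$ and $u=Y'(x_j)$. Then $X=f^i\circ X'$, $Y=Y'\circ f^{n-j}$ and $X'\circ Y'=f^{j-i}$. ∎

## 6. Two maps

**Proof of Theorem C.** The components of genus at most $1$ of the curves $(f^n,g^n)^{-1}(V)$ form an inverse system of nonempty finite sets. So there are irreducible curves $V_n$ of genus at most $1$ with $V_0=V$ and $(f,g)(V_{n+1})=V_n$.

Embed the union of their function fields in $\Omega$. This gives generic points $(x_n,y_n)$ of $V_n$ with $f(x_{n+1})=x_n$ and $g(y_{n+1})=y_n$.

The towers $F=\bigcup\mathbb C(x_n)$ and $G=\bigcup\mathbb C(y_n)$ have a low compositum. By Lemma 3.2, $\widehat F=\widehat G=:L$. So the two shifts extend to automorphisms $\sigma,\tau$ of the same field $L$, with
$$\sigma x_n=f(x_n),\qquad\tau y_n=g(y_n).$$
By Lemma 4.1, $L$ is not flat.

We claim that the stabilizer in $\operatorname{Aut}(L)$ of any function field $E\subset L$ is finite. By Lemma 4.2(a), the subgroup $\operatorname{Aut}(L/E)$ has finite index in it. The orbit of $x_0$ under $\operatorname{Aut}(L/E)$ is finite, since $x_0$ is algebraic over $E$. The stabilizer of $x_0$ lies in $\operatorname{Gal}(L/F)$ by Proposition 4.3, and this group is finite by Lemma 4.2(b). This proves the claim. Consequently, only finitely many automorphisms of $L$ carry one given function field onto another.

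For $j\ge0$, put $H_j=\mathbb C(x_0,y_j)$, and let $i(j)$ be the largest $i$ with $x_i\in H_j$. The function $i(j)$ is nondecreasing. We have two finiteness statements:

- By Proposition 5.2, the field $\sigma^{i(j)}H_j$ belongs to the finite set $\mathcal E$.
- The field $\tau^jH_j$ is an extension of $\mathbb C(y_0)$ in $L$ of degree $[H_j:\mathbb C(y_j)]\le[H_0:\mathbb C(y_0)]$. By Lemma 3.3, it too belongs to a finite set independent of $j$.

The automorphism $\sigma^{i(j)}\tau^{-j}$ carries the second field onto the first. So it takes only finitely many values, and there are $j<j'$ with
$$\sigma^{i(j)}\tau^{-j}=\sigma^{i(j')}\tau^{-j'}.$$
Thus $\sigma^a=\tau^b$, where $a=i(j')-i(j)\geq0$ and $b=j'-j\ge1$. Since $\tau^by_0=g^b(y_0)\ne y_0$, we have $a\ge1$.

This automorphism sends $(x_0,y_0)$ to $(f^a(x_0),g^b(y_0))$ and fixes the coefficients of the equation of $V$. So the latter point lies on $V$. As $(x_0,y_0)$ is generic and $(f^a,g^b)$ is finite, $(f^a,g^b)(V)=V$. ∎

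**Proof of the Corollary.** Apply Theorem C to the diagonal. For some $n$, all components of $f^n(X)=g^n(Y)$ have genus at least $2$. By (F5), the set $f^n(\mathbb P^1(K))\cap g^n(\mathbb P^1(K))$ is finite. At most $2n$ points of $O_f(x)\cap O_g(y)$ lie outside it. ∎

## 7. Proof of Theorems A and B

Assume the hypotheses of Theorem B. Every coordinate has finite fibres on $V$, so every orbit $O_{f_i}(z_i)$ is infinite. Let $Z\subset\mathbb N^r$ be the set of exponent vectors in the theorem. It is infinite, and each value of each coordinate occurs only finitely often in it.

In Steps 1 and 2 we prove invariance of $V$ when $r=2$, writing $f,g,x,y$ for $f_1,f_2,z_1,z_2$.

**Step 1: one of $f,g$ is non-special.** By symmetry, assume it is $f$. Let $K$ be the field generated by $x$, $y$ and the coefficients of $f$ and $g$. Fix $l\geq 0$. All but finitely many $(m,n)\in Z$ have $m,n\ge l$. They give infinitely many $K$-points $(f^{m-l}(x),g^{n-l}(y))$ on $(f^l,g^l)^{-1}(V)$. By (F5), this curve has a component of genus at most $1$. Theorem C gives $(f^a,g^b)(V)=V$.

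**Step 2: both are special.** By (F4), write $f\circ\pi_1=\pi_1\circ\alpha$ and $g\circ\pi_2=\pi_2\circ\beta$, where $\alpha$ and $\beta$ are endomorphisms of $\mathbb G_1$ and $\mathbb G_2$. Since $x$ and $y$ have infinite orbits, they lift to non-torsion points $P$ and $Q$.

The points $(\alpha^mP,\beta^nQ)$ lie in the finitely generated group $\mathbb Z[\alpha]P\times\mathbb Z[\beta]Q$. Infinitely many of them lie on one component $W$ of $(\pi_1,\pi_2)^{-1}(V)$. Let $Z'\subset Z$ be the set of their exponents. By (F6), $W$ is a coset of a connected one-dimensional subgroup $H$.

Both projections $H\to\mathbb G_i$ are isogenies. They identify both algebras $\operatorname{End}(\mathbb G_i)\otimes\mathbb Q$ with the number field $k=\operatorname{End}(H)\otimes\mathbb Q$. They also identify both groups $\mathbb G_i(\mathbb C)\otimes\mathbb Q$ with the $k$-vector space $\Lambda=H(\mathbb C)\otimes\mathbb Q$. In $\Lambda$ we have $P,Q\ne0$, and there is a fixed $R$ with
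$$\alpha^mP-\beta^nQ=R\qquad\text{for all }(m,n)\in Z'.$$

Suppose $R\ne0$. Apply a $k$-linear form that vanishes at none of $P,Q,R$. This gives $u\alpha^m+u'\beta^n=1$ on $Z'$, with fixed $u,u'\in k^\times$. Neither $\alpha$ nor $\beta$ is a root of unity, so this contradicts (F6). Hence $R=0$.

Choose $(m,n)$ and $(m+a,n+b)$ in $Z'$ with $a,b\ge1$. Comparing the two equations gives $\alpha^a=\beta^b$ in $k$. Thus, for a suitable integer $l\geq1$, the map $(\alpha^a,\beta^b)\circ[l]$ restricts to an endomorphism of $H$. Since $[l]H=H$, the map $(\alpha^a,\beta^b)$ preserves $H$. It also sends the point $(\alpha^mP,\beta^nQ)$ of $W$ to a point of $W$. So it preserves $W$, and $(f^a,g^b)(V)=V$.

Taking $V$ to be the diagonal in Steps 1 and 2 proves Theorem A.

**Step 3: general $r$, and the structure of $Z$.** For $2\le i\le r$, let $V_i$ be the projection of $V$ to the coordinates $1$ and $i$. Apply Steps 1 and 2 to each $V_i$ and pass to a common multiple. This gives positive integers $a_1,\dots,a_r$ with $(f_1^{a_1},f_i^{a_i})(V_i)=V_i$ for all $i\geq 2$. Put
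$$\Phi=(f_1^{a_1},\dots,f_r^{a_r}),\qquad V^+=\{w\in(\mathbb P^1)^r:(w_1,w_i)\in V_i\text{ for all }i\geq 2\}.$$
The closed set $V^+$ contains $V$ and satisfies $\Phi(V^+)\subset V^+$. Its fibres over the first coordinate have size at most some constant $D$. So it has dimension one, and there are only finitely many distinct curves $\Phi^l(V)$.

We claim that $Z$ meets at most $a_1D$ cosets of $\mathbb Z\mathbf a$. Otherwise, $D+1$ elements of $Z$ in distinct cosets have first coordinates congruent modulo $a_1$. Add non-negative multiples of $\mathbf a$ to make their first coordinates equal. Since all the orbits are infinite, this produces $D+1$ distinct points in one fibre of $V^+$, a contradiction.

Some coset therefore contains infinitely many elements of $Z$. So $V$ has infinite intersection with $\bigcup_{l\ge1}\Phi^l(V)$, which is a finite union of irreducible curves. Hence $\Phi^l(V)=V$ for some $l\ge1$.

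Replace $\mathbf a$ by $l\mathbf a$. Then $Z+\mathbf a\subset Z$, and $Z$ still meets only finitely many cosets of $\mathbb Z\mathbf a$. Its intersection with each of them has the form $\mathbf n+\mathbb N\mathbf a$. This proves Theorem B. ∎
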